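\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newenvironment{xpl}{\medskip\noindent{\bf Example.}}{\hfill$\Box$\medskip}
\newcommand{\ro}{\mathring{r}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CH}{\mathbb{C}\mathcal{H}_2}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Almost-Einstein Metrics and Mostow Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Riemannian metric on a compact complex-hyperbolic surface whose trace-free Ricci curvature is small in $L^2$ is shown to be close to the standard metric, up to diffeomorphism and scale, with a linear estimate. No bound on curvature, diameter or Sobolev constant is assumed. Away from a set of controlled volume and perimeter, a similar estimate holds for all metrics, with an absolute constant.
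\end{abstract}

\bigskip

A metric on a compact 4-manifold is Einstein exactly when its trace-free Ricci tensor $\ro$ vanishes, and the scale-invariant integral $\int|\ro|^2d\mu$ measures the failure of this condition. There are few 4-manifolds on which the Einstein metric is known to be unique \cite{survey}. Besson, Courtois and Gallot \cite{bcg} proved uniqueness for real-hyperbolic 4-manifolds, and Seiberg-Witten theory then supplied the complex counterpart \cite{leb}. Throughout, $X=\CH/\Gamma$ is a compact complex-hyperbolic surface, and $g_0$ is its standard metric, scaled to have sectional curvature in $[-4,-1]$ and scalar curvature $-24$.

\begin{thm}[LeBrun]\label{old}
If $g$ is an Einstein metric on $X$, then $\lambda\varphi^*g=g_0$ for some diffeomorphism $\varphi$ and some constant $\lambda>0$.
\end{thm}

One would like this conclusion to survive a small error in the Einstein equation. The obstacle is that an $L^2$ curvature bound does not by itself prevent parts of a manifold from collapsing. Results on integral pinching therefore assume a Sobolev inequality \cite{yang}, or else some positivity of curvature \cite{cgy,gap}. The stability theorems attached to \cite{bcg} assume a pointwise Ricci bound \cite{bbcg} or control of the volume entropy \cite{song}. We will see that on $X$ no auxiliary hypothesis is needed.

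\begin{thm}\label{main}
Let $1\le q<4$. There are constants $\varepsilon,C>0$, depending only on $X$ and $q$, with the following property. If $g$ is any smooth Riemannian metric on $X$ with $\int|\ro|^2d\mu_g<\varepsilon$, then there are a diffeomorphism $\varphi:X\to X$ and a constant $\lambda>0$ such that
$$\|\lambda\varphi^*g-g_0\|_{W^{1,q}(X,g_0)}\le C\Big(\int_X|\ro|^2d\mu_g\Big)^{1/2}.$$
\end{thm}

Theorem \ref{old} is the case $\ro=0$. If we allow an exceptional set, of the kind used by Song \cite{song}, then both the smallness assumption and the dependence on $X$ disappear.

\begin{thm}\label{global}
Let $g$ be any smooth Riemannian metric on $X$, and let $\delta=\int|\ro|^2d\mu_g$. Write $g=e^{2v}\hat g$, where $\hat g$ has scalar curvature $-24$. Then there are an open set $U\subset X$ and an open embedding $\varphi:U\to X$, with $\frac12g_0\le\varphi^*\hat g\le2g_0$, such that
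\begin{align*}
\|\varphi^*\hat g-g_0\|^2_{W^{1,2}(U,g_0)}+\|dv\|^2_{L^2(X,\hat g)}&\le C\delta,\\
\Vol_{g_0}(X\setminus U)+\mathcal H^3_{g_0}(\partial U)+\Vol_{\hat g}(X\setminus\varphi(U))&\le C\delta .
\end{align*}
Here $\mathcal H^3$ is Hausdorff measure, and $C$ is an absolute constant.
\end{thm}

The linear dependence on $\delta$ in Theorem \ref{global} is optimal; see the end of \S\ref{sw}. The proof replaces the appeal to Mostow rigidity in \cite{leb} by a direct estimate. A Seiberg-Witten solution makes the metric nearly K\"ahler on average. This is enough to run Munteanu's argument \cite{mun1,mun2} on harmonic functions, and the result is then fed into the barycenter construction of \cite{bcg}. The same estimate gives a quantitative form of the equality case of the Miyaoka-Yau inequality (Theorem \ref{miyau}).

\section{Seiberg-Witten Estimates}\label{sw}

In \S\S\ref{sw}--\ref{defect}, the letter $C$ denotes absolute constants. We write $\Delta=-\nabla^*\nabla$, and $r$ and $s$ for the Ricci and scalar curvatures. Volume forms are usually omitted from integrals. On a compact oriented 4-manifold \cite{bes},
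\begin{equation}\label{gb}
4\pi^2(2\chi\pm3\tau)=\int\Big(2|W_\pm|^2+\frac{s^2}{24}-\frac{|\ro|^2}{2}\Big).
\end{equation}
In particular, $\chi(X)=3\tau(X)$, and the volume of $g_0$ is $V_X=\pi^2\chi(X)/6$.

\begin{defn}
A compact connected oriented 4-manifold $M$ is {\em admissible} if it has a spin$^c$ structure with $c_1^2=2\chi+3\tau>0$ for which the Seiberg-Witten equations $D_A\Phi=0$, $F_A^+=i\sigma(\Phi)$ have a solution for every metric.
\end{defn}

This holds if $2\chi+3\tau>0$ and some orientation-compatible almost-complex structure has non-zero Seiberg-Witten invariant. Thus every K\"ahler-Einstein surface with $s<0$, and in particular $X$, is admissible \cite{wit,leb}. With the conventions of \cite{leb}, a solution satisfies $|\sigma(\Phi)|^2=|\Phi|^4/8$ and
\begin{equation}\label{wb}
4\nabla^*\nabla\Phi+s\Phi+|\Phi|^2\Phi=0 .
\end{equation}
Since $c_1^2>0$, we have $\Phi\not\equiv0$. An admissible manifold therefore has no metric with $s\ge0$, and each of its conformal classes contains a unique metric with $s=-24$. The following lemma keeps track of the errors in the arguments of \cite{leb,weyl}.

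\begin{lem}\label{swlem}
Let $M$ be admissible, let $g$ have $s=-24$ and volume $V$, and set $\delta_0=\int|\ro|^2+(\chi-3\tau)_+$. Then
\begin{equation}\label{vol}
\frac{\pi^2}{18}(2\chi+3\tau)\le V\le\frac{\pi^2}{6}\chi+C\delta_0 .
\end{equation}
There is a smooth self-dual 2-form $\eta$, with $|\eta|=\sqrt2\,\theta$ and $0\le\theta\le1$, such that
\begin{equation}\label{eta}
\int\big(|\nabla\eta|^2+1-\theta^2\big)\le C\delta_0 .
\end{equation}
Moreover,
\begin{equation}\label{weyl}
\int\big(|W_-|^2+(|W_+|-\sqrt{24})^2\big)\le C\delta_0 .
\end{equation}
\end{lem}

\begin{proof}
Take a solution, and put $\theta=|\Phi|^2/24$ and $\eta=\sigma(\Phi)/6$. The maximum principle applied to (\ref{wb}) gives $\theta\le1$. Also
$$72\int\theta^2=\int|F_A^+|^2\ge4\pi^2(2\chi+3\tau).$$
This is the lower bound in (\ref{vol}). The upper bound follows from (\ref{gb}) with the minus sign, and combining these two relations gives
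$$72\int(1-\theta^2)+6\int|W_-|^2\le16\pi^2(\chi-3\tau)+\frac32\int|\ro|^2 .$$
By (\ref{wb}), $\int|\nabla\Phi|^2=144\int\theta(1-\theta)$. Since $|\nabla\eta|\le C|\nabla\Phi|$, this proves (\ref{eta}).

The Weitzenb\"ock formula for self-dual forms implies
$$0\le\int\big(|\nabla\eta|^2-2W_+(\eta,\eta)-8|\eta|^2\big).$$
As $|W_+(\eta,\eta)|\le2\sqrt{2/3}\,|W_+|$, we get $\int|W_+|\ge\sqrt{24}\,V-C\delta_0$. On the other hand, (\ref{gb}) and (\ref{vol}) give $\int|W_+|^2\le24V+C\delta_0$. Expanding the square proves (\ref{weyl}).
\end{proof}

Now let $g=e^{2v}\hat g$, where $\hat g$ has scalar curvature $-24$. Then $e^{2v}s_g=-24-6(\Delta v+|\nabla v|^2)$. Since $\int|W_\pm|^2$ is conformally invariant, (\ref{gb}) yields
\begin{equation}\label{conf}
\int|\ro_g|^2d\mu_g=\int\Big(|\ro_{\hat g}|^2+24|\nabla v|^2+3(\Delta v+|\nabla v|^2)^2\Big)d\mu_{\hat g},
\end{equation}
where everything on the right is computed with $\hat g$. This proves the estimate for $dv$ in Theorem \ref{global}. Applied to $g=e^{2tv}g_0$ as $t\to0$, it also shows that $C\delta$ cannot be replaced there by $o(\delta)$.

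\section{Harmonic Measure}\label{harm}

Let $(M,g)$ be a compact connected oriented Riemannian 4-manifold with a map $F:M\to X$ of degree $d>0$. The image of $\pi_1(M)$ has finite index in $\Gamma$, so $\pi_1(M)$ acts on the sphere $\partial\CH$ without finite orbits.

The compact manifold $(\tilde M\times\partial\CH)/\pi_1(M)$ is foliated by quotients of $\tilde M$. By Garnett's theorem \cite{gar}, it carries a harmonic measure, that is, a finite measure whose conditional measures on the leaves have harmonic densities. Lifting this measure, we obtain an equivariant family of measures
$$\mu_x=k(x,\cdot)\,\mu_o,\qquad x\in\tilde M,$$
on $\partial\CH$, where each $k(\cdot,\xi)$ is a positive harmonic function equal to $1$ at the base point $o$. The total mass of $\mu_x$ is a harmonic function on $M$, so we may take it to be $1$. By Harnack's inequality, $\log k$ and its derivatives in $x$ are locally bounded, uniformly in $\xi$.

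These measures have no atoms. Otherwise $\mu_x\{\xi\}$ would attain a positive maximum at some $(x_0,\xi_0)$. The harmonic function $x\mapsto\mu_x\{\xi_0\}$ would then be constant. By equivariance, every point in the infinite orbit of $\xi_0$ would have the same positive mass.

Let $\E$ denote integration in $\xi$ against $\mu_x$, and set
$$p=-\tfrac14\nabla\log k,\qquad u=|p|^2,\qquad S=\nabla p,\qquad G=4\E[pp^T],\qquad P=\E[u].$$
All the averages we use descend to $M$. We have $\E[p]=0$ and $\tr S=4u$. For any tensor $T$ depending on $\xi$,
\begin{equation}\label{rules}
\nabla\E[T]=\E[\nabla T-4p\otimes T],\qquad\Delta\E[T]=\E[\Delta T-8\nabla_pT].
\end{equation}
The Ricci identity gives $\Delta p-8\nabla_pp=r(p)$. Writing $Q=S-2pp^T$, we deduce from (\ref{rules}) that
\begin{align}
\Delta G&=8\E[S^2]+rG+Gr,\label{boch}\\
\operatorname{div}\E[up]&=2\E[S(p,p)],\label{spp}\\
8\E[Q_{ij}p_l]&=\nabla_iG_{jl}+\nabla_jG_{il}-\nabla_lG_{ij}.\label{chris}
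\end{align}
Averaged Bochner formulas of this kind were used in \cite{wang,mun2} to bound the Kaimanovich entropy.

We next recall the barycenter construction \cite{bcg}. Let $B_\xi$ be the Busemann function of $\xi\in\partial\CH$. Its gradient $\nu$ has unit length, and its Hessian is
$$b=\one-\nu\nu^T+(J\nu)(J\nu)^T .$$
Because $\mu_x$ has no atoms, $\E[B_\xi]$ is a proper function on $\CH$ with positive-definite Hessian. Its unique critical point $f(x)$ depends smoothly and equivariantly on $x$, so we obtain a smooth map $f:M\to X$ homotopic to $F$. From now on $\nu$ and $b$ are evaluated at $f(x)$. Put
$$H=4\E[\nu\nu^T],\qquad Z=4\E[\nu p^T],\qquad K=\E[b]=\one-\tfrac14(H-JHJ^{-1}).$$
Differentiating $\E[\nu]=0$ gives $K\,df=Z$. The Jacobian $j=\det df$ satisfies $\int j=dV_X$.

\begin{xpl}
If $(M,g)=(X,g_0)$, we may take $k=e^{-4B_\xi}$. Then $f$ is the identity, $p=\nu$, $S=b$, and $G=H=Z=K=\one$.
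\end{xpl}

We measure the pointwise distance from this example by the continuous function
$$m=|G-\one|^2+\min_O\E|p-O\nu|^2,$$
where $O$ ranges over the orientation-preserving isometries $T_{f(x)}X\to T_xM$. The first assertion of the next lemma is the Jacobian inequality of \cite{bcg}.

\begin{lem}\label{alg}
We have $|j|\le P^2$ and $m\le C\big((P-1)^2+P^2-j\big)$.
\end{lem}

\begin{proof}
The statement is algebraic, with $j=\det Z/\det K$. Suppose first that $P=1$, so that $\tr G=\tr H=4$. By Cauchy-Schwarz, $Z=H^{1/2}RG^{1/2}$ for some $R$ of operator norm at most $1$. Thus
$$j=\Theta\,\det R\,\sqrt{\det G},\qquad\Theta=\frac{\sqrt{\det H}}{\det K}.$$
Since $H-JHJ^{-1}$ anticommutes with $J$, it is diagonal in some orthonormal basis $e_1,Je_1,e_2,Je_2$. Write the diagonal entries of $H$ in this basis as $a_i\pm b_i$, where $|b_i|\le a_i$, $a_1+a_2=2$ and $a_1\ge a_2$. Then
$$\det K=\prod(1-b_i^2/4),\qquad\det H\le\prod(a_i^2-b_i^2).$$
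Bernoulli's inequality gives $a_i^2-b_i^2\le a_i^2(1-b_i^2/4)^n$ whenever $na_i^2\le4$. There are three cases.
\begin{itemize}
\item If $a_1^2\le4/3$, take $n=3$. Then $\det H\le(\det K)^3$, so $\Theta\le(\det H)^{1/6}$.
\item If $4/3<a_1^2\le2$, take $n=2$. Then $\Theta\le a_1a_2<0.98$.
\item If $2<a_1^2<4$, then $(a_1^2-b_1^2)(1-b_1^2/4)^{-2}\le4/(4-a_1^2)$. Taking $n=2$ in the other factor gives $\Theta^2\le4(2-a_1)/(2+a_1)<0.7$. (If $a_1=2$, then $\Theta=0$.)
\end{itemize}
Hence $|j|\le1$.

If $1-j$ is small, then $\det H$, $\det G$ and $\det R$ are all at least $1-C(1-j)$. Therefore $|H-\one|^2+|G-\one|^2\le C(1-j)$, and $R$ is within $C(1-j)$ of an orientation-preserving isometry. Using this isometry to identify the two tangent spaces, we find
$$\E|p-\nu|^2=2-\tfrac12\tr Z\le\tfrac14|H^{1/2}-G^{1/2}|^2+C(1-j)\le C(1-j).$$
Thus $m\le C(1-j)$. This also holds if $1-j$ is not small, since $m\le C$.

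For general $P>0$, apply the above to $p/\sqrt P$. This gives $|j|\le P^2$, and gives the bound on $m$ when $P\ge1/2$. If $P\le1/2$, then $m\le C$ and the bound is trivial. If $P=0$, then $j=0$.
\end{proof}

\section{The Miyaoka-Yau Defect}\label{defect}

Assume now that $M$ is admissible, that $g$ has $s=-24$, and that $F:M\to X$ has degree $d>0$. Define
\begin{equation}\label{delta}
\delta=\int_M|\ro|^2+\big(\chi(M)-3\tau(M)\big)_++\big(\chi(M)-d\chi(X)\big)_+ .
\end{equation}
Then $\delta_0\le\delta$, and (\ref{vol}) gives $V-dV_X\le C\delta$.

Regard the form $\eta$ of Lemma \ref{swlem} as a skew endomorphism. Then $\eta=\theta I$, where $I$ is an orthogonal, positively oriented complex structure on each tangent space; where $\theta=0$ we choose $I$ measurably. Guided by the example in \S\ref{harm}, we set
$$S_0=u\one-pp^T+(Ip)(Ip)^T,\qquad T=S-S_0,$$
$$D=\E[(u-1)^2]+\E|T|^2+P^2-j .$$
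The function $D$ is bounded and non-negative. By Lemma \ref{alg} and the definitions,
\begin{equation}\label{crude}
m\le CD,\qquad\E\big[u^2+|S|^2\big]\le C(1+D).
\end{equation}

\begin{lem}\label{grad}
For each $R>0$, $\displaystyle\int_{\{P\le R\}}|\nabla G|^2\le C_R\Big(\delta+\int D\Big)$, where $C_R$ depends only on $R$.
\end{lem}

\begin{proof}
We have $S_0^2=u^2\one-u\,pp^T+3u(Ip)(Ip)^T$. By (\ref{crude}) and Cauchy-Schwarz, $\E[S^2]$ therefore differs from $\frac32\one$ by at most $C(\sqrt D+D)$. Since $r=-6g+\ro$, equation (\ref{boch}) gives
$$|\Delta G|\le C\big(\sqrt D+D+|\ro||G|\big).$$
The function $w=(1+|G-\one|^2)^{1/2}$ satisfies
$$\Delta w\ge w^{-3}|\nabla G|^2-w^{-1}|G-\one|\,|\Delta G| .$$
Here $|G-\one|\le\min(w,C\sqrt D)$ and $|G|\le Cw$, so the last term is at most $C(D+|\ro|^2)$ in absolute value. Now integrate, noting that $w$ is bounded in terms of $R$ on $\{P\le R\}$.
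\end{proof}

The next estimate is the heart of the matter. When $\eta$ is parallel, the integration by parts in its proof is Munteanu's \cite{mun1}. The new point is that (\ref{chris}) and Lemma \ref{grad} make the errors caused by $\nabla\eta$ quadratically small.

\begin{thm}\label{key}
$\displaystyle\int_MD\le C\delta$.
\end{thm}

\begin{proof}
Given $\epsilon\in(0,1)$, choose $R$ and a smooth function $\psi:[0,\infty)\to[0,1]$ with $\psi=1$ on $[0,10]$, $\psi=0$ on $[R,\infty)$, and $|t\psi'(t)|\le\epsilon$. Set $\zeta=\psi(P)\eta=\vartheta I$, where $\vartheta=\psi(P)\theta$. Identify vectors with 1-forms, and let
$$\alpha=\zeta p,\qquad\Psi=d\alpha-2p\wedge\alpha .$$
By (\ref{rules}), $d\,\E[\alpha\wedge d\alpha]=\E[\Psi\wedge\Psi]$, so $\int\E[\Psi\wedge\Psi]=0$. In an orthonormal basis,
$$\Psi=\vartheta\Psi_0+N,\qquad\Psi_0=\sum e_i\wedge IQe_i,\qquad N=\sum e_i\wedge(\nabla_i\zeta)p .$$
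The terms of $\E[\Psi\wedge\Psi]$ that involve $N$ are bounded by a constant times $|\nabla\zeta|\,|\E[Q\otimes p]|+P|\nabla\zeta|^2$. Hence, by (\ref{chris}),
\begin{equation}\label{rem}
\Big|\int\vartheta^2\,\E[\Psi_0\wedge\Psi_0]\Big|\le\mathcal R:=C\int\big(|\nabla\zeta||\nabla G|+P|\nabla\zeta|^2\big).
\end{equation}

At a given $(x,\xi)$, choose the basis so that $p=\sqrt u\,e_1$, $e_2=Ie_1$ and $e_4=Ie_3$. Then $S_0=u\operatorname{diag}(0,2,1,1)$ and $\tr T=0$. Put $y=T_{33}+T_{44}=-T_{11}-T_{22}$, so that $y^2\le|T|^2$. Direct expansion gives
$$|S|^2+4S(p,p)=6u^2-2uy+|T|^2 .$$
The form $\Psi_0$ is of type $(1,1)$ with respect to $I$. Its diagonal coefficients are $Q_{11}+Q_{22}=-y$ and $Q_{33}+Q_{44}=2u+y$, and its off-diagonal part is anti-self-dual. Thus ${*}(\Psi_0\wedge\Psi_0)\le-2y(2u+y)\le-4uy$. It follows that
\begin{align}
|S|^2+4S(p,p)-\tfrac12\vartheta^2{*}(\Psi_0\wedge\Psi_0)&\ge6u^2+|T|^2-2(1-\vartheta^2)uy\nonumber\\
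&\ge6u^2+\tfrac12|T|^2-2(1-\vartheta^2)u^2.\label{point}
\end{align}

We now average (\ref{point}) and integrate over $M$. The trace of (\ref{boch}) gives
$$\int\E|S|^2=6\int P-\frac14\int\langle\ro,G-\one\rangle,$$
while $\int\E[S(p,p)]=0$ by (\ref{spp}). We also have $\int(1-j)=V-dV_X\le C\delta$ and
$$6\E[u^2]-6P+3(1-j)\ge3\E[(u-1)^2]+3(P^2-j).$$
Finally,
$$2(1-\vartheta^2)\E[u^2]\le\tfrac52\E[(u-1)^2]+10(1-\theta^2).$$
Indeed, where $P\le10$ this follows from $\vartheta=\theta$ and $u^2\le\frac54(u-1)^2+5$. Where $P\ge10$ it follows from $P^2\le\frac54(P-1)^2$, which implies $\E[u^2]\le\frac54\E[(u-1)^2]$. Combining these facts with (\ref{eta}), (\ref{crude}) and (\ref{rem}), we obtain
\begin{equation}\label{half}
\frac12\int D\le C\delta+C\int|\ro|\sqrt D+\mathcal R .
\end{equation}

It remains to estimate $\mathcal R$. The term $\psi'(P)\,dP\otimes\eta$ in $\nabla\zeta$ is supported in $\{P\ge10\}$, and has norm at most $C\epsilon|\nabla G|/P$. On this set $D\ge81$, so that
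$$|\nabla G|^2\le CP\,\E|Q|^2\le CPD$$
by (\ref{rules}) and (\ref{crude}). Therefore
$$\mathcal R\le C\epsilon\int D+C\int_{\{P\le R\}}\big(|\nabla\eta||\nabla G|+R|\nabla\eta|^2\big).$$
Fix $\epsilon$ so that $C\epsilon\le1/4$; this makes $R$ an absolute constant. Then (\ref{half}), (\ref{eta}) and Lemma \ref{grad} give
$$\int D\le C\delta+C\sqrt\delta\,\Big(\delta+\int D\Big)^{1/2},$$
and the result follows.
\end{proof}

This has the following geometric meaning.

\begin{thm}\label{miyau}
Let $M$ be admissible, let $F:M\to X$ have degree $d>0$, let $g$ be a metric on $M$ with $s=-24$, and define $\delta$ by (\ref{delta}). Then there are a smooth map $f$ homotopic to $F$ and an open set $\Omega\subset M$ with smooth boundary such that $j>0$ and $\frac12g\le f^*g_0\le2g$ on $\overline\Omega$, and
$$\int_\Omega\big(|f^*g_0-g|^2+|\nabla df|^2\big)+\int_{M\setminus\Omega}(1+|j|)+\mathcal H^3(\partial\Omega)\le C\delta .$$
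In particular, if $\delta=0$, then $f$ is a Riemannian covering.
\end{thm}

\begin{proof}
Let $m_0$ be a small absolute constant, and consider a point where $m\le m_0$. Identify the two tangent spaces by the minimizing isometry $O$. Then $G$, $H$, $Z$, $K$ and $df$ are all within $C\sqrt m$ of $\one$. This gives the pointwise assertions and the bound $|f^*g_0-g|^2\le CD$. It also shows that
$$m=|G-\one|^2+P+1-\tfrac12\tr(Z^TZ)^{1/2}$$
is smooth near such a point.

By (\ref{rules}), for any tangent vector $Y$,
\begin{align*}
\nabla_YZ&=4\E\big[(b\,dfY)p^T+\nu(SY)^T-4\langle p,Y\rangle\nu p^T\big],\\
\nabla_YH&=4\E\big[(b\,dfY)\nu^T+\nu(b\,dfY)^T-4\langle p,Y\rangle\nu\nu^T\big].
\end{align*}
Replace $S$ by $S_0$, with an error of at most $C\sqrt D$. What remains is a bounded linear combination of first and third moments of $(\nu,p)$, and the first moments vanish. In the third moments, replace $\nu$ by $p$. The error is at most $C\sqrt{m(1+D)}\le C\sqrt D$. Hence
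$$|\nabla Z|+|\nabla H|\le C\big(|\E[p\otimes p\otimes p]|+\sqrt D\big).$$
Now $Q=L(pp^T)+T$, where the operator $L(A)=(\tr A)\one-3A+IAI^{-1}$ on symmetric matrices has eigenvalues $2$, $-2$ and $-4$. Inverting $L$ in (\ref{chris}) gives
$$|\E[p\otimes p\otimes p]|\le C\big(|\nabla G|+\sqrt D\big).$$
Since $df=K^{-1}Z$, Lemma \ref{grad} and Theorem \ref{key} now imply
$$\int_{\{m\le m_0\}}\big(|\nabla df|^2+|\nabla m|^2\big)\le C\delta .$$

On $\{m\ge m_0/2\}$ we have $1+|j|\le1+P^2\le CD$, so the integral of $1+|j|$ over this set is at most $C\delta$. By Cauchy-Schwarz, the coarea formula and Sard's theorem, $m$ has a regular value $m_1\in(m_0/2,m_0)$ whose level set has area at most $C\delta$. Take $\Omega=\{m<m_1\}$.
\end{proof}

\begin{xpl}
Let $M\to X$ be a cyclic cover of degree $d$, branched along a smooth totally geodesic complex curve $\Sigma$. Then $M$ has ample canonical bundle, and so is admissible. We have $\chi(M)=d\chi(X)+(d-1)|\chi(\Sigma)|$, and $\tau(M)\ge d\tau(X)$ because $\Sigma^2<0$. Thus {\em every} Einstein metric on $M$, scaled to have $s=-24$, has $\delta\le2d|\chi(\Sigma)|$ and volume at least $dV_X$. When $|\chi(\Sigma)|/V_X$ is small, Theorem \ref{miyau} says that all Einstein metrics on $M$, K\"ahler or not, nearly agree with the pull-back of $g_0$ on most of their volume.
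\end{xpl}

\begin{proof}[Proof of Theorem \ref{global}]
Apply Theorem \ref{miyau} to $\hat g$, with $M=X$ and $F$ the identity. By (\ref{conf}), the number (\ref{delta}) is at most $\int|\ro_g|^2d\mu_g$. The number of preimages in $\Omega$ is locally constant on $X\setminus f(\partial\Omega)$. Let $U$ be the open subset on which it equals $1$, and let $\varphi:U\to\Omega$ be the inverse of $f$.

Then $\partial U\subset f(\partial\Omega)$, so $\mathcal H^3(\partial U)\le C\delta$. Since $f$ has degree one and $j>0$ on $\Omega$, the complement of $U$ lies in $f(M\setminus\Omega)$, and so has volume at most $C\delta$. Next,
$$\int_{\Omega\setminus\varphi(U)}j=\Vol_{g_0}(X\setminus U)-\int_{M\setminus\Omega}j\le C\delta,$$
which bounds the volume of $M\setminus\varphi(U)$. Finally, the connections of $\hat g$ and $f^*g_0$ on $\Omega$ differ by $(df)^{-1}\nabla df$, which gives the $W^{1,2}$ estimate.
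\end{proof}

\section{The Sobolev Inequality}\label{sobolev}

From now on, $g=e^{2v}\hat g$ and $\delta$ are as in Theorem \ref{global}, with $\delta$ small, and constants may depend on $X$ and $q$. In this section all norms refer to $\hat g$. By (\ref{vol}), its volume satisfies $V_X\le V\le V_X+C\delta$.

Suppose that $\phi:X\to[0,1]$ is Lipschitz and vanishes on at least half of the volume. Extend $\phi\circ\varphi$ by zero outside $U$. Covering $\partial U$ by small balls shows that the resulting function on $(X,g_0)$ has total variation at most $C\int|\nabla\phi|+C\delta$. It also vanishes on a definite fraction of $X$. The Sobolev-Poincar\'e inequality of $g_0$ therefore gives
\begin{equation}\label{approx}
\int\phi^{4/3}\le C\Big(\int|\nabla\phi|\Big)^{4/3}+C\delta .
\end{equation}
This inequality does not detect collapsed regions of tiny volume. To rule them out we use the next lemma, a relative of Colding's monotonicity formula \cite{col}. Let $\beta(t)=(1+e^{-t/2})^{-1}$, so that $0<\beta'\le\beta/2$ and $|\beta''|\le\beta'/2$.

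\begin{lem}\label{mono}
For any smooth function $w$, with $h=\Delta w+|\nabla w|^2$,
$$\int\beta'(w)\big(|\nabla^2w|^2+|\nabla w|^4\big)\le C\int\beta(w)\big(h^2+|\ro|^2+|\nabla w|^2\big).$$
\end{lem}

\begin{proof}
Put $a=|\nabla w|^2$ and $\ell=\nabla^2w(\nabla w,\nabla w)$. Let $Y$ be the trace-free part of $\nabla^2w-dw\otimes dw$, so that
$$|Y|^2=|\nabla^2w|^2-2\ell+a^2-\tfrac14(h-2a)^2 .$$
Integration by parts gives, for $\gamma=\beta$ or $\beta'$,
\begin{align*}
\int\gamma\ell&=-\frac12\int\big(\gamma a\Delta w+\gamma'a^2\big),\\
\int\beta\big(|\nabla^2w|^2+r(\nabla w,\nabla w)\big)&=\int\big(\beta(\Delta w)^2+\beta'(a\Delta w-\ell)\big),\\
\int\beta\langle\ro,Y\rangle&=-\int(\beta+\beta')\,\ro(\nabla w,\nabla w).
\end{align*}
The last line uses $\operatorname{div}\ro=0$, which holds because $s$ is constant. Substituting $\Delta w=h-a$ and $r=-6\hat g+\ro$, we find
\begin{multline*}
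\int\Big(\beta|Y|^2+\frac{\beta'-\beta''}{2}a^2\Big)\\
=\int\beta\Big(\frac34h^2+6a+\langle\ro,Y\rangle\Big)+\int\beta'\Big(\frac32ah+\ro(\nabla w,\nabla w)\Big).
\end{multline*}
Since $\beta'-\beta''\ge\beta'/2$, the cross terms can be absorbed on the left. To finish, use $|\nabla^2w|\le|Y|+C(a+|h|)$.
\end{proof}

\begin{thm}\label{sob}
If $\delta$ is sufficiently small, then $\|\phi\|_4\le C\|\phi\|_{W^{1,2}}$ for every smooth function $\phi$, and $\|\phi\|_4\le C\|\nabla\phi\|_2$ if $\phi$ has median zero.
\end{thm}

\begin{proof}
If the first assertion fails, there is a sequence of metrics with $\delta\to0$, carrying functions with $\|\phi\|_4=1$ and $\epsilon:=\|\phi\|^2_{W^{1,2}}\to0$. We suppress the index. The first eigenvalue of $-\Delta+1-\kappa\phi^2$ is $1$ for $\kappa=0$ and is non-positive for $\kappa=\epsilon$. It therefore vanishes for some $\kappa\in(0,\epsilon]$. Put $z=\kappa\phi^2$, and write the positive eigenfunction as $e^w$, where $w$ has median zero. Then
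$$\Delta w+|\nabla w|^2=1-z,\qquad z\ge0,\qquad\|z\|_2\to0 .$$
In particular $\int|\nabla w|^2\le V$. Passing to a subsequence, we may define, for all integers $n\ge1$,
$$a_n=\lim\Vol\{w>n\},\qquad b_n=\limsup\int_{\{n<w<n+1\}}|\nabla w|^4 .$$
Applying (\ref{approx}) to $\min(1,w_+/n)$ shows that $a_n\to0$.

Write $\beta_n=\beta(w-n)$. Multiplying the equation for $w$ by $\beta_n$ and integrating gives $\int\beta_n|\nabla w|^2\le2\int\beta_n$. Lemma \ref{mono}, applied to $w-n$, then yields
$$b_n\le C\limsup\int\beta_n\le C\big(a_{\lceil n/2\rceil}+e^{-n/4}\big),$$
so $b_n\to0$. Now apply (\ref{approx}) to $\phi_n=\min(1,(w-n)_+)$. By H\"older's inequality,
$$a_{n+1}\le Cb_n^{1/3}a_n .$$
Thus $a_n$ tends to zero faster than any exponential.

On the other hand, multiplying $\Delta e^w=(1-z)e^w$ by $1-\phi_n$ gives
$$\int(1-\phi_n)(1-z)e^w=\int_{\{n<w<n+1\}}e^w|\nabla w|^2 .$$
The left side is at least $\Vol\{0\le w\le n\}-e^{n+1}\int z$. In the limit we obtain
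$$\tfrac12V_X-a_n\le e^{n+1}\sqrt{a_nb_n},$$
which is absurd for large $n$.

If the second assertion fails, then by the first there is a sequence with $\delta\to0$, carrying functions of median zero with $\|\phi\|_2=1$ and $\|\nabla\phi\|_2\to0$. These are bounded in $L^4$. By (\ref{approx}), applied to $\min(1,(\pm\phi)_+)$, they tend to zero in measure. This contradicts $\|\phi\|_2=1$.
\end{proof}

We can now control the conformal factor. Rescale $g$ so that $v$ has median zero, and fix $q'$ with $\max(q,2)<q'<4$.

\begin{lem}\label{factor}
Given an integer $n\ge1$, if $\delta$ is sufficiently small then $\|e^{n|v|}\|_4\le C$ and $\|v\|_{q'}+\|\nabla v\|_{q'}\le C\sqrt\delta$.
\end{lem}

\begin{proof}
Let $h=\Delta v+|\nabla v|^2$. By (\ref{conf}), $\|h\|_2+\|\nabla v\|_2\le C\sqrt\delta$, and hence $\|v\|_4\le C\sqrt\delta$. For any integer $l$, Theorem \ref{sob} gives
$$\|e^{lv}-1\|_4^2\le C\int|\nabla e^{lv}|^2=\frac{Cl^2}{1-2l}\int he^{2lv}\le C|l|\sqrt\delta\,\|e^{lv}\|_4^2 .$$
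Taking $l=\pm n$ proves the first claim. By Lemma \ref{mono}, the Lipschitz function $\beta'(v)^{1/2}|\nabla v|$ has $W^{1,2}$ norm at most $C\sqrt\delta$, so the same is true of its $L^4$ norm. Since $1/\beta'(v)\le Ce^{|v|/2}$, H\"older's inequality completes the proof.
\end{proof}

\section{Ricci Flow}\label{flow}

With the Sobolev inequality in hand, we can smooth $\hat g$ in the manner of Yang \cite{yang}. Let $g_t$ solve the rescaled Ricci flow
$$\partial_tg_t=-2\mathcal E,\qquad\mathcal E=r+6g_t,$$
with initial metric $\hat g$; the symbol $g_0$ continues to denote the standard metric. The inequality $s\ge-24$ is preserved, so the volume form is non-increasing. Also $\partial_t\mathcal E=\Delta\mathcal E+Rm*\mathcal E-12\mathcal E$, where $Rm$ is the curvature tensor.

\begin{lem}\label{smooth}
There is a time $t_1>0$ such that, if $\delta$ is sufficiently small, the flow exists on $[0,t_1]$ with a uniform Sobolev inequality, and satisfies
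$$|\nabla^lRm|\le C_lt^{-1-l/2},\qquad|\nabla^l\mathcal E|\le C_l\sqrt\delta\,t^{-1-l/2}\qquad(l\ge0),$$
$$\sup_t\|\mathcal E\|_2^2+\int_0^{t_1}\|\nabla\mathcal E\|_2^2\,dt\le C\delta .$$
\end{lem}

\begin{proof}
By (\ref{weyl}), there is an absolute constant $c$ such that $y=(|Rm|-c)_+$ initially satisfies $\int y^2\le C\delta$. We use a consequence of Perelman's entropy formula, due to Zhang \cite{zhang}: along the Ricci flow on a compact 4-manifold,
$$\|\phi\|_4^2\le C\int\big(|\nabla\phi|^2+(1+|s|)\phi^2\big),$$
where $C$ depends only on the initial Sobolev inequality, an initial lower bound for $s$, and an upper bound for the time. In view of Theorem \ref{sob}, for $t\le1$ we therefore have $\|\phi\|_4\le C\|\phi\|_{W^{1,2}}$ as long as $\|y\|_2$ is less than a suitable constant $\sigma$.

Now $(\partial_t-\Delta)|Rm|\le C(1+|Rm|^2)$. For $n=2,3$, multiply this by $y^{n-1}$ and use $\int y^{n+1}\le\|y\|_2\|y^{n/2}\|_4^2$. After decreasing $\sigma$, we get
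$$\frac{d}{dt}\int y^n+\int y^{n+1}\le C\Big(1+\int y^n\Big)$$
as long as $\|y\|_2\le\sigma$. The case $n=2$ shows that this condition persists, while the flow exists, up to a definite time $t_1$, and that $\int\!\!\int y^3\le C$. The case $n=3$ then gives $\int y^3\le C/t$. Since $3$ exceeds half the dimension, Moser iteration on $[t/2,t]$ gives $|Rm|\le C/t$. The flow therefore exists up to time $t_1$, and Shi's estimates bound the derivatives of $Rm$.

In the same way, after decreasing $\sigma$ once more,
$$\frac{d}{dt}\int|\mathcal E|^2\le-2\int|\nabla\mathcal E|^2+C\int(1+y)|\mathcal E|^2\le-\int|\nabla\mathcal E|^2+C\int|\mathcal E|^2 .$$
Initially $\mathcal E=\ro_{\hat g}$, so the integral bounds follow. The pointwise bounds on $\mathcal E$ are then the interior estimates for its linear evolution equation at the scale $\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
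By Theorem \ref{old}, we may assume that $\delta>0$. Let $g'=g_{t_1}$. By Lemma \ref{smooth}, the metrics $g'$ have uniformly bounded geometry and volume, and hence bounded diameter. As $\delta\to0$ they subconverge smoothly, modulo diffeomorphisms, to metrics on $X$ with $r=-6g$. By Theorem \ref{old}, these limits are isometric to $g_0$.

For small $\delta$, we can therefore choose a diffeomorphism $\varphi$ so that $\varphi^*g'$ is $C^{2,1/2}$-close to $g_0$ and is in Bianchi gauge with respect to $g_0$. In this gauge the linearization of $r+6g$ is $\frac12(\nabla^*\nabla-2\mathring R)$. This operator is invertible because $g_0$ has negative curvature, by Koiso's theorem \cite[\S12.H]{bes}. The Schauder estimate and Lemma \ref{smooth} now give
\begin{equation}\label{end}
\|\varphi^*g'-g_0\|_{C^2}\le C\sqrt\delta .
\end{equation}

It remains to compare $g$ with $g'$. Define functions on $X$ by
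$$\Lambda=\int_0^{t_1}|\mathcal E|\,dt,\qquad\Lambda_1=\int_0^{t_1}|\nabla\mathcal E|\,dt .$$
We compute their norms using the volume form of $g'$, which is the smallest one along the flow. Interpolating in Lemma \ref{smooth} gives $\|\mathcal E\|_n\le C\sqrt\delta\,t^{-1+2/n}$ for all $n\ge2$, so that $\|\Lambda\|_n\le Cn\sqrt\delta$. Summing the exponential series, we see that $e^\Lambda$ is bounded in any given $L^n$ once $\delta$ is small. Similarly,
$$\|\Lambda_1\|_{q'}\le C\int_0^{t_1}\|\nabla\mathcal E\|_2^{2/q'}\big(\sqrt\delta\,t^{-3/2}\big)^{1-2/q'}dt\le C\sqrt\delta .$$
The last step is H\"older's inequality in $t$, which applies because $\frac32\cdot\frac{q'-2}{q'-1}<1$ when $q'<4$.

Any two metrics along the flow agree to within a factor of $e^{2\Lambda}$, and the time derivative of the connection is bounded by $3|\nabla\mathcal E|$. Thus $g=e^{2v}\hat g$ satisfies
$$|g-g'|_{g'}+|\nabla^{g'}g|_{g'}\le Ce^{2|v|+5\Lambda}\big(|v|+|dv|_{\hat g}+\Lambda+\Lambda_1\big).$$
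By Lemma \ref{factor} and the above, the last factor has $L^{q'}$ norm at most $C\sqrt\delta$, while the exponential is bounded in any given $L^n$. H\"older's inequality gives $\|g-g'\|_{W^{1,q}(g')}\le C\sqrt\delta$. Together with (\ref{end}), this proves the theorem, with $\lambda$ the constant by which $g$ was rescaled in \S\ref{sobolev}.
\end{proof}

The same proof applies to any admissible $M$ with an orientation-preserving homotopy equivalence to $X$, using the case $\delta=0$ of Theorem \ref{miyau} in place of Theorem \ref{old}. Such a manifold is therefore diffeomorphic to $X$ as soon as it carries one metric with $\int|\ro|^2d\mu<\varepsilon$. The argument does not reach the scale-invariant endpoint $q=4$ in Theorem \ref{main}, and it says nothing about smooth structures that are not admissible.

\begin{thebibliography}{99}
\bibitem{bes} A. Besse, {\em Einstein Manifolds}, Springer, 1987.
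\bibitem{bbcg} L. Bessi\`eres, G. Besson, G. Courtois and S. Gallot, Differentiable rigidity under Ricci curvature lower bound, {\em Duke Math. J.} 161 (2012).
\bibitem{bcg} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, {\em Geom. Funct. Anal.} 5 (1995).
\bibitem{cgy} S.-Y. A. Chang, M. Gursky and P. Yang, A conformally invariant sphere theorem in four dimensions, {\em Publ. Math. IH\'ES} 98 (2003).
\bibitem{col} T. H. Colding, New monotonicity formulas for Ricci curvature and applications I, {\em Acta Math.} 209 (2012).
\bibitem{gar} L. Garnett, Foliations, the ergodic theorem and Brownian motion, {\em J. Funct. Anal.} 51 (1983).
\bibitem{leb} C. LeBrun, Einstein metrics and Mostow rigidity, {\em Math. Res. Lett.} 2 (1995).
\bibitem{weyl} C. LeBrun, Weyl curvature, Einstein metrics, and Seiberg-Witten theory, {\em Math. Res. Lett.} 5 (1998).
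\bibitem{survey} C. LeBrun, An overview of Einstein 4-manifolds, arXiv:2609.03033.
\bibitem{mun1} O. Munteanu, A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds, arXiv:math/0703098.
\bibitem{mun2} O. Munteanu, On a characterization of the complex hyperbolic space, arXiv:0802.0307.
\bibitem{gap} OpenAI, An $L^2$ Einstein gap for nonnegatively curved four-manifolds, preprint, 2026, github.com/openai/math.
\bibitem{song} A. Song, Entropy and stability of hyperbolic manifolds, arXiv:2302.07422.
\bibitem{wang} X. Wang, Harmonic functions, entropy, and a characterization of the hyperbolic space, arXiv:0711.4592.
\bibitem{wit} E. Witten, Monopoles and four-manifolds, {\em Math. Res. Lett.} 1 (1994).
\bibitem{yang} D. Yang, Convergence of Riemannian manifolds with integral bounds on curvature I, II, {\em Ann. Sci. \'Ecole Norm. Sup.} 25 (1992).
\bibitem{zhang} Q. S. Zhang, A uniform Sobolev inequality under Ricci flow, {\em Int. Math. Res. Not.} (2007), with erratum and addendum.
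\end{thebibliography}

\end{document}
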